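\documentclass[11pt,letterpaper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumitem,mathtools}
\numberwithin{equation}{section}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\Qd}{\mathcal Q}
\newcommand{\Hs}{\mathsf H}
\newcommand{\Ts}{\mathsf T}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Uniqueness of four-end solutions]
{Uniqueness and Morse index of the four-end solutions of the Allen--Cahn equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a four-end solution of the Allen--Cahn equation in $\R^2$ is determined, up to a rigid motion, by the angle between its ends. Moreover, every four-end solution has Morse index one, and its only bounded Jacobi fields come from translations. This completes the classification of the entire solutions of Morse index one in the plane.
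\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\noindent This paper concerns the simplest unstable entire solutions $u:\R^2\to(-1,1)$ of the Allen--Cahn equation
\begin{equation}\label{eq:AC}
\Delta u=W'(u)\quad\text{in }\R^2,\qquad W(u)=\tfrac12(1-u^2)^2.
\end{equation}
A dilation by $\sqrt2$ turns \eqref{eq:AC} into $-\Delta u=u-u^3$; in our normalization the transition profile is $\tanh t$. The linearized operator and the second variation of the energy are
\[
L=-\Delta+6u^2-2,\qquad Q(f)=\int_{\R^2}\bigl(|\nabla f|^2+(6u^2-2)f^2\bigr)\,dx.
\]
A \emph{Jacobi field} is an entire solution of $L\phi=0$. The \emph{Morse index} of $u$ is the largest dimension of a subspace of $C_c^\infty(\R^2)$ on which $Q$ is negative definite.

Solutions of index zero are one-dimensional~\cite{BCN,GG}; see \cite{CFFFS,LLWWWW} for the recent extension to $\R^3$. The next case is index one. By work of Wang and Wei~\cite{WW} (see also~\cite{Mantoulidis}), a solution of index one is a \emph{four-end solution} in the sense of~\cite{DKP}: its nodal set is asymptotic to four half-lines, and along each of them it converges to the transition profile.

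The first example was the saddle solution of Dang, Fife, and Peletier~\cite{DFP}, which vanishes on two orthogonal lines. Schatzman~\cite{Schatzman} proved that it has index one, and Kowalczyk and Liu~\cite{KL} proved that it is nondegenerate. Examples with almost parallel ends were built from the Toda system by del Pino, Kowalczyk, Pacard, and Wei~\cite{DKPW}.

The general theory began with Gui's proof~\cite{Gui2012} that every four-end solution has two orthogonal axes of symmetry, and with the moduli space theory of del Pino, Kowalczyk, and Pacard~\cite{DKP}. Kowalczyk, Liu, and Pacard~\cite{KLP1,KLP2} then showed that, modulo rigid motions, the four-end solutions form a single smooth curve, along which the angle between the ends takes every value. They also proved uniqueness when the ends are almost parallel. Later, Gui, Liu, and Wei~\cite{GLW} obtained a solution with any prescribed angle by a mountain pass argument.

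These results leave open whether the angle determines the solution. The curve might fold, producing several solutions with the same angle and solutions of higher index. To our knowledge, this had not been excluded even for orthogonal ends. For minimal surfaces, the corresponding statement is the uniqueness of Scherk's singly periodic surfaces~\cite{MW}. For the elliptic sine-Gordon equation it was proved by Liu and Wei~\cite{LW}, using an integrable structure that is not available for~\eqref{eq:AC}.

Recently, Lee and Sarnataro~\cite{LS} proved a uniqueness theorem for global minimizers asymptotic to the Simons cone in $\R^{2m}$, $m\ge4$. They compare two solutions through the difference of their stress--energy tensors. Stability gives a sign to quantities formed from this relative tensor, and its conservation law then contradicts the behaviour at infinity. We adapt this idea to the unstable planar setting and show that the curve has no folds.

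\subsection*{Setup and main results}
We call a function \emph{even} if it is even in both $x_1$ and $x_2$, and we write $\Qd=\{x_1\ge0,\ x_2\ge0\}$.

\begin{definition}\label{def:moduli}
Let $\M$ be the set of even four-end solutions of \eqref{eq:AC} with
\[
u_{x_1}>0\quad\text{for }x_1>0,\qquad u_{x_2}<0\quad\text{for }x_2>0.
\]
The \emph{angle} $\alpha(u)\in(0,\pi/2)$ of $u\in\M$ is the angle between the $x_1$-axis and the end of $u$ that lies in $\Qd$.
\end{definition}

By \cite{Gui2012}, every four-end solution belongs to $\M$ after a rigid motion.

\begin{theorem}\label{thm:main}
The map $\alpha:\M\to(0,\pi/2)$ is a diffeomorphism. In particular, there is exactly one $u_\alpha\in\M$ with angle $\alpha$. Each $u_\alpha$ has Morse index one, and its bounded Jacobi fields are the linear combinations of $\partial_{x_1}u_\alpha$ and $\partial_{x_2}u_\alpha$.
\end{theorem}

Together with \cite{Gui2012,WW}, this gives the following classification.

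\begin{corollary}
An entire solution $u:\R^2\to(-1,1)$ of \eqref{eq:AC} has Morse index one if and only if it coincides with some $u_\alpha$ after a rigid motion. Up to rigid motions, the saddle solution is the only four-end solution with orthogonal ends.
\end{corollary}

The proof uses the explicit form of $W$ quantitatively, and we claim nothing for other double-well potentials.

\subsection*{Method of the proof}
At a critical point of $\alpha$, the tangent vector to $\M$ is a bounded even Jacobi field $\phi$. We show that a solution of index one has no such field. A continuity argument starting at the saddle solution then gives the theorem.

In the plane, the conservation law for the stress--energy tensor can be integrated to a map $p:\R^2\to\R^2$. This potential appears in \cite{Smyrnelis,Wang2017}, and it encodes the Hamiltonian identities of~\cite{Gui2008}. With $v=u-u^3/3$ and $P=W(u)-\frac12|\nabla u|^2$, we observe that
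\[
|dp|^2-dv^2=P^2|dx|^2.
\]
Thus $(p,v)$ is a conformal spacelike surface in Minkowski space, much as in Calabi's correspondence between minimal and maximal surfaces~\cite{Calabi}. Its boundary is a lightlike quadrilateral that depends only on $\alpha$.

The infinitesimal version of the relative stress--energy tensor of~\cite{LS} describes how $\phi$ moves this surface. The normal component $\Psi$ of the motion solves a linear equation $\B\Psi=0$, obtained from $L\phi=0$ by a transformation of Moutard type. Since $\phi$ is bounded, the boundary does not move, and $\Psi\to0$ at infinity. The sign information, which in~\cite{LS} comes from stability, comes here from the index: a nodal domain argument in the style of Cheng~\cite{Cheng} gives $\Psi>0$; see Proposition~\ref{prop:relative}.

In place of the differential inequality of~\cite{LS}, we then use a strict supersolution of $\B$ that stays positive at infinity; see Proposition~\ref{prop:super}. It is the normal component of a conformal Killing field of Minkowski space, with two correction terms when the ends are almost parallel. The geometric picture only motivates the formulas, all of which are verified directly.

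\subsection*{Outline of the paper}
Section~\ref{sec:prelim} recalls the known structure of $\M$ and proves three preliminary lemmas. In Section~\ref{sec:stress} we integrate the stress--energy tensor and its relative version, and construct $\Psi$. Section~\ref{sec:pointwise} bounds the solution in terms of its angle, and Section~\ref{sec:super} uses these bounds to construct the supersolution. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}. The differential identities are derived in Appendix~\ref{app:identities}.

\subsection*{AI disclosure}
This paper was written by an AI system. No step relies on machine computation.

\subsection*{Notation}
The following quantities are attached to $u\in\M$. Since $u$ is not one-dimensional, Modica's inequality~\cite{Modica} is strict~\cite{CGS}, so $P>0$ and $0<D\le1$.

\begin{itemize}
\item[-] $a=\sin\alpha$, $b=\cos\alpha$, $\nu=(a,-b)$.
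\item[-] $g=1-u^2$, $v=u-u^3/3$; $u_0,g_0,v_0$ are the values of $u,g,v$ at $0$.
\item[-] $\Phi=\operatorname{artanh}u$, $\xi=\nabla\Phi=\nabla u/g$; $\theta$ is the polar angle of $\xi$.
\item[-] $D=1-|\xi|^2$, $\omega=\frac12(1+|\xi|^2)$, $P=W(u)-\frac12|\nabla u|^2=\frac12g^2D$.
\item[-] $\Hs$, $h$: Equation \eqref{eq:AC} reads $\Delta\Phi=-2uD$, so $\nabla^2\Phi=\frac D2(\Hs-2uI)$ with $\Hs$ symmetric and trace-free. Its eigenvalues are $\pm h$, $h\ge0$.
\item[-] $E=h^2-2-2u^2$, $N=(\Hs+2uI)\xi$.
\item[-] $\B f=-\Delta f-2\Hs\xi\cdot\nabla f+DEf$.
\item[-] $\beta=4u/g^2$. A prime on a function of $v$ denotes $d/dv=g^{-1}d/du$; thus $\beta'=4(1+3u^2)/g^4$.
\end{itemize}

\section{Preliminary estimates}\label{sec:prelim}

We first state the results on $\M$ that we use.

\begin{theorem}[\cite{DKP,KLP1,KLP2,Schatzman}]\label{thm:known}
The set $\M$ is a connected smooth one-dimensional manifold. It contains the saddle solution, which has Morse index one, and $\alpha:\M\to(0,\pi/2)$ is smooth and onto. There is a smooth function $c$ on $\M$ such that, with $\bar u(x)=\tanh(\nu\cdot x+c)$,
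\begin{equation}\label{eq:asymptotics}
|u-\bar u|+|\nabla(u-\bar u)|\le Ce^{-\delta|x|}\qquad\text{in }\Qd,
\end{equation}
where $C,\delta>0$ are locally uniform on $\M$. If $s\mapsto u_s$ is a local parametrization of $\M$, then $\partial_su_s$ is a nonzero Jacobi field, and $\partial_s(u_s-\bar u_s)$ is bounded in $\Qd$.
\end{theorem}

In particular,
\begin{equation}\label{eq:P-decay}
P+|\nabla u-g\nu|\le Ce^{-\delta|x|}\qquad\text{in }\Qd.
\end{equation}
We shall use the identities
\begin{equation}\label{eq:Lg}
Lg=-4P,\qquad L(ug)=6u|\nabla u|^2,
\end{equation}
and the fact that $L$ satisfies the maximum principle for bounded functions on any open set where $6u^2-2$ has a positive lower bound; see, for instance, \cite[Lemma~2.3]{LS}.

\begin{lemma}\label{lem:h}
Every $u\in\M$ satisfies $h\le7/3$.
\end{lemma}

\begin{proof}
Set $\ell=\log h$. Where $h\ge7/3$, we have $E=(h^2-4)+2g\ge h^2/4$ and $E^2\ge8g(h^2-4)\ge\frac92gh$. Hence \eqref{apeq:log-h} gives
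\[
\Delta\ell+4|\nabla\ell|\ge DE+|\xi|^2\Bigl(\frac{E^2}{h^2}-\frac{4g}h\Bigr)
\ge DE+\frac{|\xi|^2E^2}{9h^2}\ge\frac{e^{2\ell}}{144}
\]
there. The function $\ell_R=\log\frac{7R^2}{3(R^2-|x|^2)}$ tends to $+\infty$ at $\partial B_R$ and satisfies
\[
\Delta\ell_R+4|\nabla\ell_R|\le(4R^{-2}+8R^{-1})e^{2\ell_R}.
\]
For large $R$, the difference $\ell-\ell_R$ therefore has no positive maximum in $B_R$. Letting $R\to\infty$ proves the lemma.
\end{proof}

Estimate \eqref{eq:P-decay} says nothing about $\xi$ where $g$ is very small. The next lemma fills this gap.

\begin{lemma}\label{lem:sectors}
Let $x^j\in\Qd$ and $|x^j|\to\infty$. If $u(x^j)\to1$, then $\liminf\xi_1(x^j)\ge a$. If $u(x^j)\to-1$, then $\liminf|\xi_2(x^j)|\ge b$.
\end{lemma}

\begin{proof}
Fix $0<a_1<a$ and $2a<k<2$, and choose $u_1\in(0,1)$ with $6u_1^2-2\ge k^2$. Let $S=\{u>u_1,\ x_1>0,\ |x|>R\}$ and $f=u_{x_1}-a_1g$. If $R$ is large, then $f\ge0$ on $\partial S\setminus\partial B_R$ by \eqref{eq:P-decay}. In $S$ we have $Lf=4a_1P>0$ and $Le^{-k|x|}\ge0$. The maximum principle gives $f\ge-Ce^{-k|x|}$ in $S$.

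The function $\Phi$ is $1$-Lipschitz and bounded on the ray through $(b,a)$. By \eqref{eq:asymptotics}, a point $x\in S\cap\Qd$ lies within distance $a|x|+C$ of this ray. Thus $g\ge e^{-2\Phi}\ge C^{-1}e^{-2a|x|}$, and
\[
\xi_1\ge a_1-Ce^{-(k-2a)|x|}\qquad\text{in }S.
\]
This proves the first assertion. The second follows by applying it to $-u(x_2,x_1)\in\M$, whose angle is $\pi/2-\alpha$.
\end{proof}

The index enters the proof only through the following lemma.

\begin{lemma}\label{lem:index}
Let $u\in\M$ have Morse index one.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If a bounded Jacobi field $f$ satisfies $f(x_0)=0$ and $\nabla f(x_0)=0$ at some point, then $f\equiv0$.
\item In $\R^2\setminus\{0\}$, the vectors $\nabla P$ and $\nabla\theta$ are nonzero and orthogonal, and $P<P(0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $f\not\equiv0$. Near $x_0$ there are at least four sectors on which $f$ has alternating signs. By the Jordan curve theorem, $f$ has at least three nodal domains $\Omega_1,\Omega_2,\Omega_3$; compare~\cite{Cheng}.

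Fix $f_0\in C_c^\infty$ with $Q(f_0)<0$. Since the index is one, $Q\ge0$ on the space $X$ of compactly supported $H^1$ functions that are $Q$-orthogonal to $f_0$. Choose a nonzero combination $f_*$ of $f\mathbf1_{\Omega_1}$ and $f\mathbf1_{\Omega_2}$ with $Q(f_*,f_0)=0$, and let $\eta_R$ be the logarithmic cutoff between the radii $R$ and $R^2$. For large $R$ we have $\eta_Rf_*\in X$, and
\[
Q(\eta_Rf_*)=\int f_*^2|\nabla\eta_R|^2\to0.
\]
By the Cauchy--Schwarz inequality on $X$, the functional $Q(f_*,\cdot)$ vanishes on $X$. It also vanishes on $f_0$, so $Lf_*=0$. As $f_*=0$ on $\Omega_3$, this contradicts unique continuation.

(ii) The origin is the only critical point of $u$. With $J$ the rotation by $\pi/2$, equation \eqref{eq:AC} gives
\[
|\nabla u|^2\nabla\theta=\nabla^2u\,J\nabla u,\qquad
\nabla P=(\Delta u\,I-\nabla^2u)\nabla u=|\nabla u|^2J^{-1}\nabla\theta.
\]
If $\nabla\theta(x_0)=0$, then (i) applies to $f=J\nabla u(x_0)\cdot\nabla u$ and shows that $u$ is one-dimensional, which is false. Finally, $P>0$ tends to zero at infinity, and its maximum can only be attained at the origin.
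\end{proof}

\section{The relative stress--energy tensor}\label{sec:stress}

The stress--energy tensor
\[
\Ts[u]=\nabla u\otimes\nabla u-\bigl(\tfrac12|\nabla u|^2+W(u)\bigr)I
\]
satisfies $\dv\Ts[u]=(\Delta u-W'(u))\nabla u$. For a solution, the rows of the matrix $-\operatorname{cof}\Ts[u]=PI+\nabla u\otimes\nabla u$ are therefore curl-free. We define $p:\R^2\to\R^2$ by
\begin{equation}\label{eq:p}
\nabla p=PI+\nabla u\otimes\nabla u,\qquad p(0)=0.
\end{equation}
Equivalently, $dp=P\,dx+\xi\,dv$. By symmetry, $p_i$ is odd in $x_i$ and even in the other variable.

\begin{lemma}\label{lem:p}
For all $x,y\in\R^2$,
\begin{equation}\label{eq:spacelike}
|v(x)-v(y)|\le|p(x)-p(y)|.
\end{equation}
In $\Qd$ we have $0\le p_1\le\frac43a$ and, as $|x|\to\infty$,
\begin{equation}\label{eq:p-infinity}
p_1=a\bigl(\tfrac23+v\bigr)+o(1),\qquad p_2=b\bigl(\tfrac23-v\bigr)+o(1).
\end{equation}
\end{lemma}

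\begin{proof}
Since $\nabla p$ is symmetric and positive definite, $p$ is the gradient of a strictly convex function on $\R^2$, and hence a diffeomorphism onto an open convex set. From $dv=g^2\xi\cdot dx$ we obtain
\begin{equation}\label{eq:conformal}
|dp|^2=P^2|dx|^2+(D+|\xi|^2)\,dv^2=P^2|dx|^2+dv^2.
\end{equation}
Integrating along the preimage of the segment from $p(x)$ to $p(y)$ gives \eqref{eq:spacelike}.

By \eqref{eq:P-decay}, the oscillation of $p-v\nu$ on $\Qd\cap\partial B_R$ tends to zero as $R\to\infty$. At the endpoint on the $x_2$-axis, $p_1=0$ and $v\to-\frac23$. At the other endpoint, $p_2=0$ and $v\to\frac23$. This proves \eqref{eq:p-infinity}. The bounds for $p_1$ follow because $p_1$ increases with $x_1$.
\end{proof}

\begin{proposition}\label{prop:relative}
Let $u\in\M$ have Morse index one, and suppose that it has a bounded even Jacobi field $\phi\not\equiv0$. Then there is a smooth function $\Psi$ such that
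\[
\B\Psi=0,\qquad\Psi>0\quad\text{in }\R^2,\qquad\Psi\to0\quad\text{as }|x|\to\infty.
\]
\end{proposition}

\begin{proof}
The relative tensor $\frac d{d\varepsilon}\Ts[u+\varepsilon\phi]\big|_{\varepsilon=0}$ is divergence-free. Hence there is a map $\dot p$ with $\dot p(0)=0$ and
\[
\nabla\dot p=\bigl(W'(u)\phi-\nabla u\cdot\nabla\phi\bigr)I+\nabla u\otimes\nabla\phi+\nabla\phi\otimes\nabla u.
\]
Put $\chi=\phi/g$ and $V=\dot p-\phi\nabla u$, and define
\[
\Psi=\xi\cdot\dot p-\omega g\phi=\xi\cdot V-P\chi.
\]
With subscripts on $u,\phi,\chi,\Phi$ denoting derivatives, we have
\begin{equation}\label{eq:dV}
\begin{aligned}
\partial_jV_i&=\bigl(W'(u)\phi-\nabla u\cdot\nabla\phi\bigr)\delta_{ij}+\phi_iu_j-\phi u_{ij}\\
&=g^2\bigl[(\chi\Delta\Phi-\xi\cdot\nabla\chi)\delta_{ij}+\chi_i\Phi_j-\chi\Phi_{ij}\bigr].
\end{aligned}
\end{equation}
Multiplying the first line by $u_i$ and summing gives
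\begin{equation}\label{eq:contact}
\nabla u\cdot dV=\phi\,dP.
\end{equation}

\medskip
\textbf{STEP 1}: $\B\Psi=0$.

By \eqref{eq:contact}, $\nabla\Psi=\nabla^2\Phi\,V-P\nabla\chi$. The second line of \eqref{eq:dV} gives
\[
\sum_{i,j}\Phi_{ij}\,\partial_jV_i=P\bigl[D(4u^2-h^2)\chi+N\cdot\nabla\chi\bigr].
\]
Moreover, $\nabla P=-PN$ by \eqref{apeq:gradients}, and $L\phi=0$ reads $\Delta\chi=4u\,\xi\cdot\nabla\chi-2gD\chi$. Since $\B\xi_i=0$ by \eqref{apeq:B-xi}, we find
\[
\begin{aligned}
\Delta\Psi+2\Hs\xi\cdot\nabla\Psi
={}&DE\,\xi\cdot V+PD(4u^2-h^2+2g)\chi\\
&+P(2N-4u\xi-2\Hs\xi)\cdot\nabla\chi=DE\,\Psi.
\end{aligned}
\]

\medskip
\textbf{STEP 2}: $V\to0$ and $\Psi\to0$ at infinity.

Take points tending to infinity in $\Qd$ with $\nu\cdot x$ bounded. Along a subsequence, the corresponding translates of $u$ converge to a one-dimensional solution, and those of $\phi$ converge to a bounded Jacobi field of it. By the Liouville theorem of \cite{BCN} (see also \cite{GG}), a bounded Jacobi field in the plane is a multiple of any positive one. Thus $\chi$ converges to a constant, while $\nabla^2\Phi\to0$. The second line of \eqref{eq:dV} shows that $\nabla V\to0$ as $|x|\to\infty$ with $\nu\cdot x$ bounded.

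The first line of \eqref{eq:dV}, Lemma~\ref{lem:h}, and \eqref{eq:asymptotics} give
\[
|\nabla V|\le Cg\le Ce^{-2|\nu\cdot x|}+Ce^{-\delta|x|}\qquad\text{in }\Qd.
\]
Consequently, $\int_{\partial B_R}|\nabla V|\to0$. Since $V_i$ vanishes on $\{x_i=0\}$, it follows that $V\to0$. Also $|P\chi|\le|\phi|\sqrt{P/2}\to0$, so $\Psi\to0$.

\medskip
\textbf{STEP 3}: $\Psi$ has a strict sign.

Set $\psi=\phi/|\nabla u|$ in $\R^2\setminus\{0\}$. Suppose that $\nabla\psi\cdot\nabla P=0$ at some $x_0\ne0$. By Lemma~\ref{lem:index}(ii), $\nabla\psi(x_0)=k\nabla\theta(x_0)$ for some $k\in\R$. Then
\[
|\nabla u|\bigl(\psi-\psi(x_0)\cos(\theta-\theta(x_0))-k\sin(\theta-\theta(x_0))\bigr)
\]
vanishes at $x_0$ together with its gradient. This function equals $\phi-e\cdot\nabla u$ for a constant vector $e$, and it is not identically zero because $\phi$ is even. This contradicts Lemma~\ref{lem:index}(i). Replacing $\phi$ by $-\phi$ if necessary, we may therefore assume that $\nabla\psi\cdot\nabla P<0$ in $\R^2\setminus\{0\}$.

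Fix $x\ne0$ and follow the flow of $-\nabla P$ from $x$. By Lemma~\ref{lem:index}(ii), the trajectory tends to infinity, and the unit vector $\nabla u/|\nabla u|$ is constant along it. We parametrize it by $P\in(0,P(x)]$ and set $Z(P)=V\cdot\nabla u/|\nabla u|$. By \eqref{eq:contact}, $dZ/dP=\psi$, so $Z$ is strictly concave. By Step~2, $Z(0+)=0$. Hence
\[
\Psi=|\xi|\Bigl(Z-P\frac{dZ}{dP}\Bigr)>0\qquad\text{at }x.
\]
The strong maximum principle gives $\Psi(0)>0$ as well.
\end{proof}

\section{Pointwise estimates in terms of the angle}\label{sec:pointwise}

In this section and the next, $u\in\M$ has Morse index one and $u_0\ge0$.

\begin{lemma}\label{lem:angle}
We have
\begin{equation}\label{eq:angle}
g^2D\le g_0^2\le\tfrac{40}3a^2\qquad\text{in }\R^2.
\end{equation}
\end{lemma}

\begin{proof}
The first inequality is $P\le P(0)$. For the second, let $x^*$ be the zero of $u$ on the half-axis $\{x_1=0,\ x_2\ge0\}$. We claim that
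\begin{equation}\label{eq:p-star}
0\le p_2(x^*)\le\tfrac23-\tfrac19g_0^2.
\end{equation}
This is clear if $u_0=0$. Otherwise, on the segment from $0$ to $x^*$ we have $|dp_2/du|=(g^2+q^2)/(2q)$ with $q=|\nabla u|$. This expression decreases in $q$ for $q\le g$, and $q^2\ge g^2-g_0^2$. Thus, with $m=1-g_0^2$,
\[
p_2(x^*)\le A(m):=\int_0^{u_0}\frac{g^2-g_0^2/2}{\sqrt{g^2-g_0^2}}\,du.
\]
Substitute $w=\sqrt{1-g^2}=\sqrt m\sin t$. Then $u=(\sqrt{1+w}-\sqrt{1-w})/\sqrt2$, so $du/dw=\sum_{j\ge0}c_jw^{2j}$ with $c_j=2^{-1/2}16^{-j}\binom{4j}{2j}$, and
\[
A(m)=\int_0^{\pi/2}\Bigl(m\cos^2t+\frac{1-m}2\Bigr)\sum_{j\ge0}c_jm^j\sin^{2j}t\,dt.
\]
The numbers $t_j=c_j\int_0^{\pi/2}\sin^{2j}t\,dt$ satisfy $t_j/t_{j-1}=(4j-1)(4j-3)/(16j^2)$. For $j\ge1$, the coefficient of $m^j$ in $A$ is therefore
\[
\frac{t_j-t_{j-1}}2+\frac{t_{j-1}}{2j}=\frac{3t_{j-1}}{32j^2}>0.
\]
Hence $A$ is convex. Since $A(0+)=\pi/(4\sqrt2)<\frac59$ and $A(1-)=\frac23$, we obtain \eqref{eq:p-star}.

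Now apply \eqref{eq:spacelike} to $x^*$ and to a point tending to infinity along the positive $x_1$-axis. By \eqref{eq:p-infinity} and \eqref{eq:p-star},
\[
\tfrac{16}9a^2\ge\tfrac49-\bigl(\tfrac23-\tfrac19g_0^2\bigr)^2\ge\tfrac{11}{81}g_0^2.
\]
Since $\frac{144}{11}<\frac{40}3$, the lemma follows.
\end{proof}

When the ends are almost horizontal, we also need to know that $u$ varies slowly in the horizontal direction.

\begin{lemma}\label{lem:small-angle}
If $a\le0.03$, then $g^2D\le0.012$ and $|\xi_1|\le\frac94a$ in $\R^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:angle}, $g^2D\le0.4a\le0.012$. In the band $\{|u|\le\frac23\}$ we have $g\ge\frac59$, so $|\xi|^2\ge0.96$. The gradient line of $u$ through a point of the band in $\Qd$ thus crosses the whole band, and it stays in $\Qd$ by symmetry. Along it, $v$ ranges over an interval of length $\frac{92}{81}$, and
\[
\frac{dp_1}{dv}=\frac{\omega\xi_1}{|\xi|^2}\ge\cos\theta.
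\]
Since $0\le p_1\le\frac43a$, the mean of $\cos\theta$ with respect to $dv$ is at most $\frac{27}{23}a$.

By Lemma~\ref{lem:h}, along the same line,
\[
\Bigl|\frac{d\theta}{du}\Bigr|\le\frac{Dh}{2g|\xi|^2}\le\frac{dY}{du},\qquad
Y(u):=\frac76\cdot\frac{0.4a}{0.96}\int_0^u\frac{dt}{(1-t^2)^3}.
\]
At $u=\frac23$ the integral equals $\frac{99}{100}+\frac3{16}\log5<1.3$, so $Y(\frac23)<0.632a$. The $dv$-mean of $|y-Y|$ over the band is a convex function of $y$, equal to $Y(\frac23)$ at $y=\pm Y(\frac23)$. Hence $\cos\theta$ differs from its mean by at most $Y(\frac23)$, and
\[
|\xi_1|\le\bigl(\tfrac{27}{23}+0.632\bigr)a<1.81a\qquad\text{in }\{|u|\le\tfrac23\}.
\]

In $\{|u|>\frac23\}$ we have $6u^2-2\ge\frac23$ and $4P\le0.024$, so $L(g+0.036)\ge0$ by \eqref{eq:Lg}. On the boundary of this set, $1.81g\le1.7(g+0.036)$. The maximum principle gives $|u_{x_1}|\le1.7a(g+0.036)$ in it. In particular,
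\[
|\xi_1|\le1.945a<\tfrac94a\cdot\tfrac{\sqrt3}2\qquad\text{in }\{g\ge\tfrac14\}.
\]
Finally, $L(|u|g)\ge0$ in $\{g<\frac14\}$ by \eqref{eq:Lg}, and $|u|=\sqrt3/2$ on the boundary of this set. Another application of the maximum principle gives $|u_{x_1}|\le\frac94a|u|g$ there.
\end{proof}

\section{Construction of a supersolution}\label{sec:super}

For $0\le\lambda\le\frac13$, define the even function
\[
F_\lambda=\bigl(y(v)-|p|^2\bigr)\omega-y'(v)\,p\cdot\xi,\qquad
y(v)=\tfrac49-v^2+\lambda\bigl(\tfrac23-v-\tfrac43a^2\bigr).
\]
We have $\beta(\frac49-v^2)=\frac49u(4-u^2)$ and $\beta(\frac23-v)=\frac43-\frac43(1+u)^{-2}$. Lemma~\ref{lem:conformal} therefore gives
\begin{equation}\label{eq:BF}
\B F_\lambda=P^2\bigl(R_\lambda+\tfrac43\lambda a^2\beta'\bigr),\qquad
R_\lambda=\Gamma+\frac23-\frac4{9g}-\frac{8\lambda}{3(1+u)^3g},
\end{equation}
where $\Gamma=2|\xi|^2+2\beta\,p\cdot\xi+\beta'|p|^2$. Note that no second derivatives of $u$ appear. Minimizing $\Gamma$ over $p$ or over $\xi$, and using $|p|\ge|v-v_0|$ from \eqref{eq:spacelike}, we find
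\begin{equation}\label{eq:Gamma}
\Gamma\ge\Bigl(1+\frac g{1+3u^2}\Bigr)(1-D),\qquad
g^4\Gamma\ge4(1+u^2)(v-v_0)^2.
\end{equation}

\begin{lemma}\label{lem:F-infinity}
We have $\liminf_{|x|\to\infty}F_\lambda\ge0$.
\end{lemma}

\begin{proof}
Take points tending to infinity in $\Qd$ along which $v$, $p$, and $\xi$ converge, and denote the limits by the same letters. By \eqref{eq:p-infinity}, $p=(a(\frac23+v),b(\frac23-v))$.

If $|v|<\frac23$, then $\xi=\nu$ and $\omega=1$. With $v_*=\frac23-\frac43a^2$, we have $p\cdot\xi=v-v_*$ and $|p|^2=v^2-2vv_*+\frac49$, so the limit of $F_\lambda$ is zero. In the remaining cases the limit is
\begin{equation}\label{eq:vertices}
\begin{aligned}
&\tfrac43a\bigl(\tfrac43+\lambda\bigr)(\xi_1-a\omega)&&\text{if }v=\tfrac23,\\
&\tfrac43b\bigl(\tfrac43-\lambda\bigr)(|\xi_2|-b\omega)&&\text{if }v=-\tfrac23.
\end{aligned}
\end{equation}
Both are nonnegative by Lemma~\ref{lem:sectors}, since $\omega\le1$.
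\end{proof}

\begin{lemma}\label{lem:negative-phase}
If $4v_0^2-\frac{10}3\lambda\ge\frac16$, then $g^4R_\lambda\ge\frac17$ in $\{u\le0\}$.
\end{lemma}

\begin{proof}
Write $u=-t$. Then $v_0-v\ge v_0+\frac23t\ge v_0(1+t)$. We also have $\frac49g^3-\frac23g^4\le\frac1{72}$ and $1+t\le\frac54(1+t^2)$. By \eqref{eq:Gamma},
\[
g^4R_\lambda\ge(1+t)^2\bigl[4v_0^2(1+t^2)-\tfrac83\lambda(1+t)\bigr]-\tfrac1{72}\ge\tfrac16-\tfrac1{72}.
\qedhere
\]
\end{proof}

We can now prove the main estimate. We call a continuous function $F$ a \emph{strict supersolution} if every $x_0\in\R^2$ has a neighbourhood on which there is a smooth $\widehat F\ge F$ with $\widehat F(x_0)=F(x_0)$ and $\B\widehat F(x_0)>0$.

\begin{proposition}\label{prop:super}
There is a strict supersolution $F$ such that $\liminf_{|x|\to\infty}F>0$.
\end{proposition}

\begin{proof}
We distinguish three cases. In the first two we find $\lambda$ for which
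\[
\Sigma_\lambda:=g^4\bigl(R_\lambda+\tfrac43\lambda a^2\beta'\bigr)
\]
has a positive lower bound on $\R^2$. Since $\B\omega=-\beta'P^2$ by \eqref{apeq:B-xi}, $g^4\beta'\le16$, and $\omega\ge\frac12$, we may then take $F=F_\lambda+\varepsilon\omega$ with $\varepsilon>0$ small.

\medskip
\textbf{CASE 1}: $u_0\le\frac12$.

Take $\lambda=0$ and write $t=|u|$. Since $0\le v_0\le\frac{11}{24}$, \eqref{eq:Gamma} gives
\[
\Sigma_0\ge4(1+t^2)\bigl(t-\tfrac13t^3-\tfrac{11}{24}\bigr)_+^2+\tfrac19(2-6t^2)g^3.
\]
The right-hand side is continuous on $[0,1]$, and it is positive for $t^2<\frac13$ and for $t=1$. For $\frac13\le t^2<1$ we have $1+t^2\ge2g$ and $t-\frac13t^3-\frac{11}{24}\ge g(t-\frac12)$, so it is at least
\[
\tfrac19g^3(66t^2-72t+20)>0.
\]

\medskip
\textbf{CASE 2}: $u_0\ge\frac12$ and $a\ge0.03$.

Take $\lambda=\frac15$. Since $v_0\ge\frac{11}{24}$, Lemma~\ref{lem:negative-phase} covers $\{u\le0\}$.

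For $0\le u\le\frac13$, we have $g\ge\frac89$, $\frac23-\frac4{9g}\ge\frac16$, and $(1-u)^3\le1-\frac{19}9u$. The second bound in \eqref{eq:Gamma} gives
\[
\begin{aligned}
\Sigma_{1/5}&\ge4\bigl(\tfrac{11}{24}-u\bigr)^2+\tfrac16\bigl(\tfrac89\bigr)^4-\tfrac8{15}\bigl(1-\tfrac{19}9u\bigr)\\
&\ge4u^2-2.55u+0.41>0.
\end{aligned}
\]

For $u\ge\frac13$, put $k=\frac49+\frac8{15}(1+u)^{-3}<0.67$. Since $\Gamma\ge1-D$,
\begin{equation}\label{eq:case2}
\Sigma_{1/5}\ge\tfrac53g^4-g^4D-kg^3+\tfrac{16}{15}a^2(4-3g).
\end{equation}
Suppose first that $g\ge\frac13$. We insert $a^2\ge\frac3{40}g^2D$ from \eqref{eq:angle}. The resulting lower bound is affine in $D$, and its values at $D=0$ and $D=1$ are
\[
g^3\bigl(\tfrac53g-k\bigr)\qquad\text{and}\qquad g^2\bigl(\tfrac23g^2-(k+0.24)g+0.32\bigr).
\]
The first is positive: either $g\ge\frac7{16}$, or $u\ge\frac34$ and $k<0.55$. The second is positive because $0.91^2<\frac83\cdot0.32$.

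If $g\le\frac13$, then $k<0.534$. We now insert $g^2D\le\frac{40}3a^2$ in \eqref{eq:case2}, and then use $\frac43a^2\ge0.0012$ and $g^2\le2g^3+g/8$. This gives
\[
\begin{aligned}
\Sigma_{1/5}&\ge\tfrac53g^4-0.534g^3+\tfrac43a^2(3.2-2.4g-10g^2)\\
&\ge0.00384-0.00438g-\bigl(0.558g^3-\tfrac53g^4\bigr)\\
&\ge0.00384-0.00146-0.00221>0,
\end{aligned}
\]
since $\max_{g>0}(\kappa g^3-\frac53g^4)=\frac\kappa4(\frac{9\kappa}{20})^3$.

\medskip
\textbf{CASE 3}: $a\le0.03$.

Set $\tau=\xi_1/\omega$. By Lemma~\ref{lem:small-angle}, $|\tau|\le\frac92a\le0.135$ and $g^2D\le0.012$. We define
\[
F=F_{1/3}+\omega\Bigl(\frac{a^2}{40}-\frac{\tau^2}{50}\Bigr)+\frac{u_+^2P^2}{6g}.
\]

We first examine $F$ at infinity, in the notation of the proof of Lemma~\ref{lem:F-infinity}. The last term tends to zero. If $|v|<\frac23$, then $\tau=a$. If $v=-\frac23$, then $|\xi_2|\ge b$, so $\xi_1\le a$, $\omega\ge b$, and $\tau^2\le a^2/b^2<\frac54a^2$. If $v=\frac23$, then $a\le\tau\le\frac92a$, and by \eqref{eq:vertices} the limit of $F/\omega$ is
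\[
\tfrac{20}9a(\tau-a)+\tfrac1{40}a^2-\tfrac1{50}\tau^2\ge\tfrac1{200}a^2.
\]
In each case the limit of $F$ has a positive lower bound.

We turn to the differential inequality. Let $w=e_1-\tau\xi$, so that $|w|^2=1-\tau^2$ and $w\cdot\xi=\tau D/2$. At a given point, use the orthonormal frame $(w,Jw)/|w|$ and write
\[
\xi=(\sigma_1,\sigma_2),\qquad
\Hs=\begin{pmatrix}2u+n_1&n_2\\ n_2&-2u-n_1\end{pmatrix},\qquad n=\sqrt{n_1^2+n_2^2}.
\]
Then $|\sigma_1|\le0.07D$ and $|(\Hs-2uI)w|=|w|n$. Let $F_*$ be the sum of the first two terms of $F$. We have $\frac49-\frac1{40}-\frac1{50}(\frac92)^2>\frac1{70}$ and $\frac2{50}(1-\tau^2)\ge0.039$. Hence \eqref{eq:BF}, \eqref{apeq:B-xi}, and \eqref{apeq:tau} give
\begin{equation}\label{eq:F-star}
P^{-2}\B F_*\ge R_{1/3}+\frac{a^2\beta'}{70}+\frac{0.039\,n^2}{g^4}.
\end{equation}
Since $\frac23-v_0\le\frac23g_0^2\le0.008$, Lemma~\ref{lem:negative-phase} shows that $\B F=\B F_*>0$ in $\{u<0\}$.

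At a point with $u\ge0$ we take $\widehat F=F_*+u^2P^2/(6g)$. In the frame above,
\[
\begin{aligned}
h^2-4u^2&=n^2+4un_1,\\
|N|^2&\le(4u|\sigma_1|+|\xi|n)^2\le(0.28D+|\xi|n)^2\le0.08+n^2,\\
\xi\cdot N&\ge n_1(\sigma_1^2-\sigma_2^2)+2n_2\sigma_1\sigma_2\ge-n_1-1.14Dn.
\end{aligned}
\]
We used $D^2+|\xi|^2\le1$ in the second line and $\sigma_2^2=1-D-\sigma_1^2$ in the third. Inserting these bounds in \eqref{apeq:u2P} yields
\[
\frac g{P^2}\,\B\Bigl(\frac{u^2P^2}g\Bigr)\ge4-6g-0.08-4\Lambda n,\qquad
\Lambda=u|4u^2-1|+1.14gD.
\]
The maximum of $u(1-u^2)|4u^2-1|$ on $[0,1]$ is attained at $u^2=(15+\sqrt{145})/40$ and is less than $0.455$. Thus $g\Lambda\le0.47$, and
\[
\frac{0.039\,n^2}{g^3}-\frac23\Lambda n\ge-\frac{g^3\Lambda^2}{0.351}\ge-0.63g.
\]
Together with \eqref{eq:F-star} and \eqref{eq:BF}, this gives
\[
\frac g{P^2}\B\widehat F\ge g\Gamma+\frac29-\frac g3-\frac8{9(1+u)^3}-0.014-0.63g+\frac{a^2g\beta'}{70}.
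\]
By \eqref{eq:Gamma}, $g\Gamma\ge g-gD+g^2/(1+3u^2)-0.012$. Moreover, for $0\le u\le1$,
\[
\frac8{(1+u)^3}=1+\frac34g+\frac{25+29u+15u^2+3u^3}{4(1+u)^5}\,g^2\le1+\frac34g+\frac{9g^2}{1+3u^2}.
\]
It follows that
\[
\frac g{P^2}\B\widehat F\ge0.085-0.047g-gD+\frac{a^2g\beta'}{70}.
\]
If $g\ge\frac16$, then $0.047g+gD\le0.047g+0.012/g<0.08$. If $g\le\frac16$, then $g\beta'\ge14/g^3$, so the last term is at least $0.09D$ by \eqref{eq:angle}, while
\[
(g-0.09)D\le0.012\,\frac{(g-0.09)_+}{g^2}\le\frac1{30}.
\]
In both cases $\B\widehat F>0$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

We first combine the two constructions.

\begin{lemma}\label{lem:rigidity}
If $u\in\M$ has Morse index one, then it has no nonzero bounded even Jacobi field.
\end{lemma}

\begin{proof}
Replacing $u$ by $-u(x_2,x_1)$ if necessary, we may assume that $u_0\ge0$. Suppose that such a field exists, and take $\Psi$ and $F$ from Propositions~\ref{prop:relative} and~\ref{prop:super}. Then $F/\Psi\to+\infty$ at infinity, so this quotient attains its minimum $\mu\in\R$ at some point $x_0$. The function $\widehat F-\mu\Psi$ has a local minimum equal to zero at $x_0$. Hence $\B\widehat F(x_0)=\B(\widehat F-\mu\Psi)(x_0)\le0$, a contradiction.
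\end{proof}

\begin{lemma}\label{lem:continuity}
Every $u\in\M$ has Morse index one.
\end{lemma}

\begin{proof}
No element of $\M$ has index zero, as none is one-dimensional. The set of elements of index one is nonempty by Theorem~\ref{thm:known}, and it is closed because the index is lower semicontinuous. Since $\M$ is connected, it suffices to prove that this set is open.

Suppose that $u_j\to u$ in $\M$, where $u$ has index one and each $u_j$ has index at least two. The four parity classes are orthogonal for the second variation of $u_j$. On functions odd in $x_i$ this form is nonnegative, because $\partial_{x_i}u_j$ is a Jacobi field with a strict sign in $\{x_i>0\}$. So $u_j$ has two even negative directions. Hence, for some $R_j$, the second even Dirichlet eigenvalue of its linearized operator on $B_{R_j}$ is zero. Let $\phi_j$ be a corresponding eigenfunction. For $u$, this eigenvalue is positive on every ball, by strict domain monotonicity. Therefore $R_j\to\infty$.

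To bound $\phi_j$, fix $0<\gamma<\min\{\delta,1\}$, write $r=|x|$, and consider
\[
K=g(1-e^{-\gamma r})+\tfrac16\gamma^2e^{-\gamma r}.
\]
By \eqref{eq:asymptotics}, $\partial_rg=O(1/r)$. Using \eqref{eq:Lg} and $6u^2-2=4-6g$, we obtain
\[
LK\ge e^{-\gamma r}\bigl(\tfrac16\gamma^2(4-\gamma^2)-C/r\bigr)-4P.
\]
By \eqref{eq:P-decay}, the right-hand side is positive for $r\ge R_0$. All constants are locally uniform on $\M$, so the same holds for $u_j$ with the same $R_0$ when $j$ is large. Comparison with these positive bounded supersolutions in $B_{R_j}\setminus B_{R_0}$ gives
\[
\sup_{B_{R_j}}|\phi_j|\le C\sup_{B_{R_0}}|\phi_j|,
\]
with $C$ independent of $j$. After normalization, a subsequence of $\phi_j$ converges to a nonzero bounded even Jacobi field of $u$. This contradicts Lemma~\ref{lem:rigidity}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $s\mapsto u_s$ be a local parametrization of $\M$. If $\frac d{ds}\alpha(u_s)=0$ at some $s$, then $\partial_s\bar u_s$ is bounded there. By Theorem~\ref{thm:known}, $\partial_su_s$ is then a nonzero bounded even Jacobi field, which Lemmas~\ref{lem:rigidity} and~\ref{lem:continuity} exclude. Thus $\alpha$ has no critical points. Since $\M$ is a connected one-dimensional manifold and $\alpha$ is onto, $\alpha$ is a diffeomorphism.

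The statement on the index is Lemma~\ref{lem:continuity}. Finally, let $f$ be a bounded Jacobi field of $u\in\M$. Its even part vanishes by Lemma~\ref{lem:rigidity}, so $f(0)=0$. Lemma~\ref{lem:index}(i), applied to the directional derivatives of $u$, shows that $\nabla^2u(0)$ is invertible. Choose $e\in\R^2$ with $\nabla^2u(0)e=\nabla f(0)$. Then $f-e\cdot\nabla u$ vanishes at the origin together with its gradient, and the same lemma gives $f=e\cdot\nabla u$.
\end{proof}

\appendix

\section{Auxiliary identities}\label{app:identities}

The identities below hold for every solution of \eqref{eq:AC} with $|u|<1$ and $P>0$.

\subsection{The Hessian of \texorpdfstring{$\Phi$}{Phi}}
From $\nabla g=-2ug\xi$ and $\nabla^2\Phi=\frac D2(\Hs-2uI)$ we get
\begin{equation}\label{apeq:gradients}
\begin{gathered}
\nabla D=-2\nabla\omega=-D(\Hs-2uI)\xi,\\
\nabla\log P=-N,\qquad\nabla\log(P/g)=-\Hs\xi.
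\end{gathered}
\end{equation}

\begin{lemma}
We have
\begin{equation}\label{apeq:log-P}
\Delta\log P=4u^2-h^2.
\end{equation}
Where $h>0$, the function $\ell=\log h$ satisfies
\begin{equation}\label{apeq:log-h}
\Delta\ell\ge DE+|\xi|^2\Bigl(\frac{E^2}{h^2}-\frac{4g}h\Bigr)-\frac8h|\nabla\ell|.
\end{equation}
\end{lemma}

\begin{proof}
Since $\nabla P=\operatorname{cof}(\nabla^2u)\nabla u$, we have $\Delta P=2\det\nabla^2u$. Substituting $\nabla^2u=g(\nabla^2\Phi-2u\,\xi\otimes\xi)$ gives
\[
\Delta P/P=D(4u^2-h^2)+4u\,\xi\cdot\Hs\xi+8u^2|\xi|^2.
\]
Subtracting $|N|^2=(h^2+4u^2)|\xi|^2+4u\,\xi\cdot\Hs\xi$ proves \eqref{apeq:log-P}.

Next let $z=x_1+ix_2$, $\zeta=2\Phi_z$, and $\mathfrak h=4\Phi_{zz}/D$, so that $|\zeta|=|\xi|$ and $|\mathfrak h|=h$. Then
\[
2\zeta_z=D\mathfrak h,\qquad2\zeta_{\bar z}=-2uD,\qquad2D_z=D(2u\zeta-\mathfrak h\bar\zeta).
\]
The compatibility condition $(D\mathfrak h)_{\bar z}=(-2uD)_z$ becomes $2\mathfrak h_{\bar z}=E\zeta$. Consequently,
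\[
2\mathfrak h_z/\mathfrak h=4\ell_z-E\bar\zeta/\bar{\mathfrak h},\qquad2E_z=4h^2\ell_z-4ug\zeta,
\]
and
\[
\Delta\ell=\operatorname{Re}2\partial_z\Bigl(\frac{E\zeta}{\mathfrak h}\Bigr)
=DE+\frac{|\xi|^2E^2}{h^2}+\operatorname{Re}\frac{8(1+u^2)\zeta\ell_z-4ug\zeta^2}{\mathfrak h}.
\]
This implies \eqref{apeq:log-h}.
\end{proof}

\subsection{The operator \texorpdfstring{$\B$}{B}}

\begin{lemma}
With $\tau=\xi_1/\omega$, we have
\begin{gather}
\B\xi_i=0,\qquad\B\omega=-\beta'P^2,\label{apeq:B-xi}\\
\B(-\omega\tau^2)=P^2\Bigl(\frac2{\omega g^4}\bigl|(\Hs-2uI)(e_1-\tau\xi)\bigr|^2-\tau^2\beta'\Bigr),\label{apeq:tau}
\end{gather}
and
\begin{equation}\label{apeq:u2P}
\begin{aligned}
\frac g{P^2}\,\B\Bigl(\frac{u^2P^2}g\Bigr)={}&4-6g+2g^2D\\
&+3u^2(h^2-4u^2)-u^2|N|^2+4ug\,\xi\cdot N.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Differentiating $\Delta\Phi=-2uD$ gives $\Delta\xi=-2gD\xi+2uD(\Hs-2uI)\xi$. Adding $2\nabla^2\Phi\,\Hs\xi=D(h^2\xi-2u\Hs\xi)$ yields $DE\xi$, so $\B\xi_i=0$. Therefore
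\[
\B\omega=\tfrac12DE(1-|\xi|^2)-|\nabla^2\Phi|^2=\tfrac12D^2(E-h^2-4u^2)=-(1+3u^2)D^2,
\]
which completes \eqref{apeq:B-xi}. Since $\B(\omega\tau)=0$, the chain rule gives
\[
\B(-\omega\tau^2)=2\omega|\nabla\tau|^2+\tau^2\B\omega.
\]
As $\omega\nabla\tau=\nabla^2\Phi\,(e_1-\tau\xi)$, this is \eqref{apeq:tau}.

By \eqref{apeq:log-P} and $\Delta\log g=4u^2D-2g|\xi|^2$, we have $\Delta\log(P/g)=(2+2u^2)|\xi|^2-h^2$. Together with \eqref{apeq:gradients}, this shows that
\[
\B\Bigl(\frac Pgf\Bigr)=\frac Pg\bigl(-\Delta f+(h^2+E)f\bigr)
\]
for every $f$. Take $f=u^2P$, and use $\Delta P/P=4u^2-h^2+|N|^2$, $\nabla(u^2)=2ug\xi$, and $\Delta(u^2)=2g^2|\xi|^2-4u^2g$. The result is \eqref{apeq:u2P}.
\end{proof}

\subsection{Conformal fields}

\begin{lemma}\label{lem:conformal}
Let $y(v)=y_0+y_1v-v^2$ and $F=(y-|p|^2)\omega-y'\,p\cdot\xi$. Then
\[
\B F=P^2\bigl(2-(\beta y)'+2|\xi|^2+2\beta\,p\cdot\xi+\beta'|p|^2\bigr).
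\]
\end{lemma}

\begin{proof}
Set $G=v\omega-p\cdot\xi$ and $\Theta=v^2-|p|^2$, so that
\[
F=y_0\omega+y_1G+\Theta\omega-2vG.
\]
By \eqref{eq:p}, $\dv p=g^2$ and $\Delta p=\nabla\dv p$. Hence
\[
\nabla v=g^2\xi,\qquad\nabla p\,\xi=\omega\nabla v,\qquad\Delta p=-4ug^2\xi,\qquad\Delta v=-4ug^2\omega.
\]
The second identity gives $\nabla G=v\nabla\omega-\nabla^2\Phi\,p$. Taking its divergence, we also get
\[
\nabla v\cdot\nabla\omega-\nabla p:\nabla^2\Phi=\xi\cdot\Delta p-\omega\Delta v=4ug^2(\omega^2-|\xi|^2)=\beta P^2.
\]
With \eqref{apeq:B-xi}, it follows that
\begin{equation}\label{apeq:dilation}
\B G=v\B\omega-\beta P^2=-(\beta v)'P^2.
\end{equation}

Next put $k=v\xi-p$. Using \eqref{eq:conformal} for $\Delta\Theta$, we have
\[
\begin{gathered}
G=\tfrac12vD+k\cdot\xi,\qquad\nabla G=\tfrac D2(\Hs-2uI)k,\qquad\nabla\omega+\omega\Hs\xi=\Hs\xi-uD\xi,\\
\nabla\Theta=2g^2\bigl(G\xi+\tfrac D2k\bigr),\qquad\Delta\Theta=-8ug^2G-4P^2.
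\end{gathered}
\]
We apply the product rule
\[
\B(f_1f_2)=f_1\B f_2-f_2\Delta f_1-2\nabla f_1\cdot(\nabla f_2+f_2\Hs\xi)
\]
to $\Theta\omega$ and to $vG$. The terms $\pm8ug^2G\omega$ cancel, and we are left with
\[
\begin{aligned}
\B(\Theta\omega-2vG)={}&P^2\bigl(4\omega-\Theta\beta'+2v(\beta v)'\bigr)\\
&+4g^2\Bigl[\xi\cdot(\nabla G+G\Hs\xi)-\bigl(G\xi+\tfrac D2k\bigr)\cdot(\Hs\xi-uD\xi)\Bigr].
\end{aligned}
\]
All terms containing $\Hs$ cancel in the square bracket, which equals
\[
uD\bigl(G|\xi|^2+(\tfrac D2-1)k\cdot\xi\bigr)=\tfrac12uD^2\,p\cdot\xi.
\]
Thus
\[
\B(\Theta\omega-2vG)=P^2\bigl(2+2|\xi|^2+(\beta v^2)'+\beta'|p|^2+2\beta\,p\cdot\xi\bigr).
\]
Combining this with \eqref{apeq:B-xi} and \eqref{apeq:dilation} proves the lemma.
\end{proof}

\end{document}
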